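\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator*{\Avg}{Avg}

\title[Torsion in the class groups of orders of large degree]{The mean number of $m$-torsion elements\\ in the class groups of orders of large degree}
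\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every sufficiently large $N$ and every $m\ge 2$, we determine the asymptotic mean number of $m$-torsion elements in the class groups of orders of degree $N$ and absolute discriminant at most $X$. For cubic orders and $m=2$ this mean tends to a finite limit, which was computed by Swaminathan. In large degree it is asymptotic to a constant times $(\log X)^\beta$, where $\beta$ counts Galois orbits on the $m$-torsion of a torus. We also obtain the first $\lfloor N/6\rfloor$ moments, and a Gaussian law for the logarithm of the size of the $m$-torsion. The results are unconditional, and they hold with the field of fractions restricted to any set of fields.

The proofs rest on a bound for the number of orders in an \'etale $\Q_p$-algebra that has the sharp exponent and is uniform in the algebra.
\end{abstract}

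\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Bhargava~\cite{Bh} proved that the $2$-torsion subgroup of the class group has mean size $\frac54$ over totally real cubic fields and $\frac32$ over complex ones. Swaminathan~\cite{Sw}, building on work of Bhargava and Varma~\cite{BV2}, solved the same problem for all cubic orders enumerated by discriminant. Write $u$ for the unit rank and $\cI(\cO)$ for the group of invertible fractional ideals of an order $\cO$. Their results together say that
\begin{equation}\label{eq-cubic}
\Avg\#\Cl(\cO)[2]=1+2^{-u}\Avg\#\cI(\cO)[2]=1+2^{-u}\,\frac{\zeta(2)}{\zeta(4)}.
\end{equation}
The proof counts orbits on a space that parametrizes cubic rings with an ideal class of order $2$. No such space is known for rings of general degree, or for ideal classes of general order.

In this paper we solve the problem for $m$-torsion, for every $m$, in all sufficiently large degrees. Let $\Sigma$ be any nonempty set of isomorphism classes of number fields of degree $N$; for instance, all fields of a given signature or Galois group. We write $\Avg_{\Sigma,X}$ for the average over the isomorphism classes of orders $\cO$ with $|\disc\cO|\le X$ and field of fractions in $\Sigma$. Each order has the customary weight $1/\#\Aut(\cO)$.

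For a field $K$ of degree $N$, let $T_K$ be the torus $(\operatorname{Res}_{K/\Q}\mathbb G_m)/\mathbb G_m$. Its $m$-torsion is the Galois module
$$T_K[m]=\mu_m^{\Hom(K,\ol\Q)}/\mu_m .$$
Let $\beta(\Sigma,m)$ be the maximum, over $K\in\Sigma$, of the number of Galois orbits of nontrivial elements of $T_K[m]$. Throughout, $N_0$ denotes a sufficiently large absolute constant.

\begin{theorem}\label{thm-main}
Let $N\ge N_0$ and $m\ge2$. There is a constant $C=C(\Sigma,m)>0$ such that, as $X\to\infty$,
$$\Avg_{\Sigma,X}\#\Cl(\cO)[m]\sim C\,(\log X)^{\beta(\Sigma,m)}.$$
\end{theorem}

The constant is a ratio of two convergent sums of Euler products; see~\eqref{eq-asymp}. For $m=2$ we obtain the following counterpart of~\eqref{eq-cubic}, in which the ideal group accounts for the whole main term.

\begin{theorem}\label{thm-two}
Let $N\ge N_0$ be odd.
\begin{itemize}[leftmargin=2em]
\item[{\rm(a)}] Let $\Sigma$ be the set of $S_N$-fields of a given signature, with unit rank $u$. Then
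$$\Avg_{\Sigma,X}\#\Cl(\cO)[2]\sim 2^{-u}\Avg_{\Sigma,X}\#\cI(\cO)[2]\sim C\,(\log X)^{(N-1)/2},$$
and $\#\Cl(\cO)[2]=2^{-u}\#\cI(\cO)[2]$ for $100\%$ of these orders.
\item[{\rm(b)}] If $N$ is prime and $\Sigma$ is the set of all fields of degree $N$, then
$$\Avg_{\Sigma,X}\#\Cl(\cO)[2]\sim C\,(\log X)^{(2^{N-1}-1)/N}.$$
\end{itemize}
\end{theorem}

Theorem~\ref{thm-main} is the cyclic case of a result on moments. For $H=\prod_i\Z/m_i\Z$, put $T_K[H]=\prod_iT_K[m_i]$. Let $\beta(K,H)$ be the number of Galois orbits of nontrivial elements of $T_K[H]$, and put $\beta(\Sigma,H)=\max_{K\in\Sigma}\beta(K,H)$.

\begin{theorem}\label{thm-moments}
Let $N\ge N_0$, and let $H$ be a finite abelian group generated by at most $N/6$ elements. There is a constant $C=C(\Sigma,H)>0$ such that
$$\Avg_{\Sigma,X}\#\Hom(\Cl(\cO),H)\sim C\,(\log X)^{\beta(\Sigma,H)}.$$
\end{theorem}

We also determine the distribution. Let $\mu_{K,m}$ and $\sigma_{K,m}^2$ be the Haar averages over $g\in\Gal(\ol\Q/\Q)$ of $\log\#T_K[m]^g$ and of its square, respectively.

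\begin{theorem}\label{thm-gauss}
Let $N\ge N_0$, $m\ge2$ and $z\in\mathbb R$. Among the orders counted by $\Avg_{\Sigma,X}$, the proportion that satisfy
$$\log\#\Cl(\cO)[m]\le\mu_{K,m}\log\log X+z\,\sigma_{K,m}\sqrt{\log\log X},\qquad K=\cO\otimes\Q,$$
tends to $\frac1{\sqrt{2\pi}}\int_{-\infty}^z\exp(-t^2/2)\,dt$. Moreover, any given finite abelian group embeds in the class groups of $100\%$ of these orders.
\end{theorem}

These theorems follow from a description of a typical order. Put $n=N-1$. Let $c$ be the integer in $[0,n]$ that maximizes $(c(n-c)+1)/(n+c)$; it is unique by Lemma~\ref{lem-F}. Put
$$\gamma=c(n-c)+1,\qquad e=n+c,\qquad \alpha=\gamma/e=(3-2\sqrt2)N+O(1).$$

\begin{defn}
Let $O$ be the maximal order of an unramified \'etale $\Q_p$-algebra of degree $N$, and fix a $c$-dimensional subspace of $O/(\Z_p+pO)$. An order in $O$ is \emph{standard} if it equals $\Z_p+pV+p^2O$, where $V\subset O$ is the preimage of a complement to that subspace. There are $p^{\gamma-1}$ standard orders, each of index $p^e$.
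\end{defn}

\begin{theorem}\label{thm-local}
Let $N\ge N_0$. There is a $\delta=\delta(N)>0$ with the following property. Let $p$ be any prime, and let $O$ be the maximal order of an \'etale $\Q_p$-algebra of degree $N$ whose discriminant has valuation $v$. Then
$$\sum_{R}[O:R]^{-\alpha}\ll_N p^{8N^{1/3}v},$$
where $R$ runs over the orders in $O$. If $v=0$, then the orders that are neither maximal nor standard contribute $\ll_N p^{-1-\delta}$ to this sum.
\end{theorem}

There are few fields of degree $N$ compared with $X^{\alpha/2}$. Theorem~\ref{thm-local} therefore implies that a typical order is obtained from an order of bounded discriminant, its \emph{core}, by passing to standard suborders at the primes dividing a large squarefree integer $q$. The torsion in the class group is then a finite sum of multiplicative functions of $q$, which we can average.

To prove Theorem~\ref{thm-local}, we attach to each order $R$ an ideal $\fm$ that solves an extremal problem (\S\ref{sec-ideal}). Extremality implies that $o(N)$ random elements of $\fm$ nearly determine $\fm^2$ (\S\ref{sec-good}). These elements then trap $\fm$ between two known lattices, and it remains to count subgroups of a finite abelian group (\S\ref{sec-local}).

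\begin{remark}
In large degree each field contains a positive proportion of all orders, and the maximal orders have density zero. This is why the problem can be solved unconditionally. It also means that our theorems prove no new case of the Cohen--Lenstra--Martinet heuristics for fields. We have not computed $N_0$, which our argument makes very large, and we do not treat the degrees $4\le N<N_0$.
\end{remark}

\subsection{Historical context and related work}
Cohen--Lenstra~\cite{CL} and Cohen--Martinet~\cite{CM} predict the distribution of class groups of maximal orders. The classical proven means are those of Davenport--Heilbronn~\cite{DH} and Bhargava~\cite{Bh}; for $3$-torsion in $2$-extensions, see~\cite{LOWW}. For orders, Bhargava and Varma found the mean $3$-torsion in degree $2$~\cite{BV3} and proved the first equality in~\eqref{eq-cubic}~\cite{BV2}. Ho, Shankar and Varma~\cite{HSV} extended that equality to orders defined by binary forms of odd degree, enumerated by height, and Swaminathan~\cite{Sw} proved that the means in those families are bounded. We know of no published asymptotic for the mean $m$-torsion over all orders of a degree $N\ge4$ enumerated by discriminant.

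Orders in a fixed field have been counted for $N\le5$; see Kaplan--Marcinek--Takloo-Bighash~\cite{KMT} and the references there. For large $N$, their upper bound for the number of orders of index at most $Y$ has exponent roughly $N/2$. Lower bounds with exponent roughly $(3-2\sqrt2)N$ are due to Brakenhoff~\cite{Br}, who used the rings between $\Z+p^2\cO_K$ and $\Z+p\cO_K$, and to Isham~\cite{Is}. See also~\cite{BPS,Liu}.

The idea that a few elements generate most of the square of an ideal comes from Sims's enumeration of $p$-groups~\cite{Sims}. Poonen~\cite{Po} adapted it to commutative algebras. In Lemma~\ref{lem-good} we also use an argument of Flanders~\cite{Fl} on spaces of matrices of bounded rank. To sum over fields, we use the theorem of Lemke Oliver and Thorne~\cite{LOT} that
\begin{equation}\label{eq-LOT}
\#\{K:[K:\Q]=N,\ |\disc K|\le X\}\ll_N X^{O((\log N)^2)},
\end{equation}
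where the constant in the exponent is absolute.

\section{Algebraic preliminaries}

In this section we express class group torsion in local terms, and then develop the structure theory needed for Theorem~\ref{thm-local}. We always assume that $N$ is sufficiently large. Implied constants in $\ll$ and $\gg$ may depend on $N$, but never on $p$.

\subsection{Class groups and ideal groups}
Let $\cO$ be an order in a number field $K$ of unit rank $u$. A subscript $p$ denotes the tensor product with $\Z_p$. Then $\cI(\cO)=\bigoplus_pK_p^\times/\cO_p^\times$, and its torsion subgroup is $\bigoplus_p\cO_{K,p}^\times/\cO_p^\times$. Define
$$S_m(\cO)=\{\xi\in K^\times/K^{\times m}:\ \xi\in\cO_p^\times K_p^{\times m}\text{ for all }p\}.$$
The following formula generalizes the exact sequences of~\cite{BV2}.

\begin{prop}\label{prop-formula}
We have $\displaystyle\#\Cl(\cO)[m]=\frac{\#\cI(\cO)[m]\cdot\#S_m(\cO)}{m^u\cdot\#\mu_m(K)}$.
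\end{prop}
\begin{proof}
Let $G$ be the group of pairs $(J,\xi)\in\cI(\cO)\times K^\times$ with $J^m=\xi\cO$, modulo the pairs $(y\cO,y^m)$. The first projection maps $G$ onto $\Cl(\cO)[m]$. Its kernel is $\cO^\times/\cO^{\times m}$, which has order $m^u\#\mu_m(\cO)$. The second projection maps $G$ onto $S_m(\cO)$. Its kernel is the quotient of $\cI(\cO)[m]$ by $\mu_m(K)/\mu_m(\cO)$. Comparing the two expressions for $\#G$ gives the formula.
\end{proof}

\subsection{The exponent $\alpha$}
Put $F(g,l)=\alpha(g+l)-l(g-l)$. Call a pair $(g,l)$ \emph{critical} if $g>0.9n$ and $0.4n<l<0.45n$.

\begin{lemma}\label{lem-F}
The integer $c$ is unique, and $\alpha=(3-2\sqrt2)N+O(1)$. For integers $0\le l\le g\le n$, we have the following.
\begin{itemize}[leftmargin=2em]
\item[{\rm(a)}] If $g\ge1$, then $F(g,l)\ge1$, with equality only when $(g,l)=(n,c)$.
\item[{\rm(b)}] If $(g,l)$ is not critical, then $F(g,l)\ge2\eta N(g+l)$, where $\eta\in(0,\frac1{100})$ is an absolute constant.
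\end{itemize}
\end{lemma}
\begin{proof}
In terms of $y=n+l$, we have
$$\frac{l(n-l)+1}{n+l}=3n-y-\frac{2n^2-1}{y}.$$
This is strictly concave in $y$, and the estimate for $\alpha$ follows. Two integer maxima would be consecutive and would force $y(y+1)=2n^2-1$, which is impossible by parity. This proves uniqueness, and (a) for $g=n$. If $l>\alpha$, then $F$ is strictly decreasing in $g$. If $l\le\alpha$, then $F(g,l)=(\alpha-l)g+\alpha l+l^2\ge\alpha>1$. This proves (a).

The function $y(x-y)/(x+y)$ is continuous on the triangle $0\le y\le x\le1$, with value $0$ at the origin. Its maximum $3-2\sqrt2$ is attained only at $(1,\sqrt2-1)$. Part (b) follows by compactness, on taking $(x,y)=(g/n,l/n)$.
\end{proof}

\subsection{Counting lattices}
We write $\len$ for the length of a $\Z_p$-module. The \emph{type} of a finite module $G$ is the nonincreasing sequence $(g_t)_{t\ge1}$, where $g_t$ is the minimal number of generators of $p^{t-1}G$. Below, all modules are generated by at most $N$ elements.

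\begin{itemize}[leftmargin=3em]
\item[(C1)] A module of type $(g_t)$ has $\ll p^{\sum_tc_t(g_t-c_t)}$ submodules with quotient of type $(c_t)$.
\item[(C2)] A lattice has at most $p^{Nd}$ overlattices of index at most $p^d$.
\item[(C3)] Let $L_0$ be a submodule of a lattice $L$. There are at most $4p^{g\kappa}$ lattices $L_0\subset L'\subset L$ such that $[L:L']=p^\kappa$ and $L'/L_0$ is generated by $g$ elements.
\end{itemize}

Statement (C1) follows from Birkhoff's formula~\cite{Bi}, which gives the exact count as
$$\prod_tp^{c_{t+1}(g_t-c_t)}\binom{g_t-c_{t+1}}{c_t-c_{t+1}}_p;$$
at most $N$ of the Gaussian binomials differ from $1$. For (C2), adjoin an element of $p^{-1}L/L$ to the lattice $L$, and repeat this $d$ times. For (C3), more than a quarter of the $g$-tuples in $L'$ generate $L'/L_0$, and each such tuple determines $L'$.

\subsection{An extremal ideal}\label{sec-ideal}
Until the end of \S\ref{sec-local}, let $O$ and $v$ be as in Theorem~\ref{thm-local}. Put
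$$\lambda=N^{2/3},\qquad b=\lceil N^{1/6}\rceil,\qquad a=\lceil N^{5/6}\rceil,\qquad r=2a,\qquad
\epsilon=\begin{cases}0&\text{if }v\le\lambda/8,\\1&\text{if }v>\lambda/8.\end{cases}$$
For a lattice $\Lambda\subset O$ of full rank, define $h(\Lambda)$ by $\Z_p\cap\Lambda=p^{h(\Lambda)}\Z_p$. Let $\ol\Lambda$ be the image of $\Lambda$ in $O/\Z_p$; it is free of rank $n$. If $\Lambda'\subset\Lambda$, then
\begin{equation}\label{eq-bar}
\len(\ol\Lambda/\ol{\Lambda'})=\len(\Lambda/\Lambda')-h(\Lambda')+h(\Lambda).
\end{equation}

Let $R\subset O$ be an order of index $p^k$. Among its ideals of finite index, including $R$ itself, fix an ideal $\fm$ that maximizes
$$\len(R/\fm^2)-\lambda\len(R/\fm).$$
To see that the maximum exists, note that every such ideal satisfies $\fm^2\supset p^k(\fm O)^2$ and $\len(O/\fm O)\le k+\len(R/\fm)$. So the displayed quantity is at most $(N+2)k-(\lambda-2)\len(R/\fm)$, while it vanishes for $\fm=R$. This also shows that $\len(O/\fm O)\ll k$.

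Maximality says that for all ideals $\fa\subset\fm\subset\fb$ of finite index in $R$,
\begin{equation}\label{eq-max}
\len(\fm^2/\fa^2)\le\lambda\len(\fm/\fa)\qquad\text{and}\qquad\len(\fb^2/\fm^2)\ge\lambda\len(\fb/\fm).
\end{equation}
We set
$$I=\fm O,\qquad Z=R/\fm,\qquad h=h(\fm),\qquad d=\len(Z)-h,\qquad \kappa=\len(I^2/\fm^2).$$
Thus $\Z_p+\fm$ has index $p^d$ in $R$.

\begin{lemma}\label{lem-ext}
The following hold.
\begin{itemize}[leftmargin=2em]
\item[{\rm(a)}] We have $\len Z[p]\le2N/\lambda$.
\item[{\rm(b)}] For each nonzero $s\in Z$, the module $s(\fm/\fm^2)$ has length at least $\lambda-1$.
\item[{\rm(c)}] We have $h-h(I)\le\kappa/\lambda$ and $2h-h(\fm^2)\le4\kappa/\lambda+\epsilon$.
\end{itemize}
\end{lemma}
\begin{proof}
Each part uses the second inequality in~\eqref{eq-max}.

For (a), let $\fb$ be the preimage of $Z[p]$. Then $p^2\fb^2\subset\fm^2$, so $\len(\fb^2/\fm^2)\le2N$.

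For (b), lift $s$ to $R$ and take $\fb=\fm+sR$. Then $\fb^2=\fm^2+s\fb$, so $\fb^2/(\fm^2+s\fm)$ is a quotient of $\fb/\fm$. Hence $s(\fm/\fm^2)$ has length at least $(\lambda-1)\len(\fb/\fm)$.

For (c), let $0\le t\le h$. Take $\fb=\fm+p^tR$, and put $J=I+p^tO$. Since $\len(\fb/\fm)\ge h-t$ and $\fb^2\subset J^2$, we get
\begin{equation}\label{eq-ht}
\lambda(h-t)\le\kappa+2\len(J/I).
\end{equation}
The choice $t=h(I)$ gives the first claim. Since $h(\fm^2)\ge h(I^2)\ge2h(I)-1$, it also gives the second claim when $\epsilon=1$.

Suppose that $\epsilon=0$. Let $t$ be the largest valuation of $I$ on an unramified field factor of $O[1/p]$, or $0$ if there is no such factor. Then $h(\fm^2)\ge2t$. The module $J/I$ is killed by $p^{h-t}$ and is supported on the ramified factors, whose degrees sum to at most $2v$. So $2\len(J/I)\le4v(h-t)\le\frac\lambda2(h-t)$, and~\eqref{eq-ht} gives $h-t\le2\kappa/\lambda$, as required.
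\end{proof}

\subsection{Good tuples}\label{sec-good}
Let $p^{j_1}\mid\cdots\mid p^{j_n}$ be the elementary divisors of $\ol\fm$ in $\ol I$. For $x=(x_1,\dots,x_r)\in\fm^r$ and $b\le i\le r$, put
$$B_i=\fm^2+Rx_1+\dots+Rx_b+\Z_px_{b+1}+\dots+\Z_px_i .$$
Here and below, $\fm^r$ and $I^r$ denote sets of $r$-tuples, while $\fm^2$ and $I^2$ are products of ideals.

\begin{defn}
The tuple $x\in\fm^r$ is \emph{good} for $R$ if:
\begin{itemize}[leftmargin=3em]
\item[(G1)] $x_1,\dots,x_b$ generate the $O$-ideal $I$;
\item[(G2)] the map $Z^b\to\ol\fm/\ol{\fm^2}$ given by $(s_i)\mapsto\sum_{i\le b}s_ix_i$ is injective;
\item[(G3)] for $b<i\le r$, the order of $x_i$ in $\ol\fm/\ol{B_{i-1}}$ is the exponent of that group;
\item[(G4)] the quotient of $\ol I$ by the span of $x_1,\dots,x_r$ is isomorphic to $\Z_p^{n-r}\oplus\bigoplus_{i\le r}\Z/p^{j_i}\Z$;
\item[(G5)] the module $\fm^2/\sum_{i,j}\Z_px_ix_j$ is generated by at most $N^{9/10}$ elements.
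\end{itemize}
\end{defn}

\begin{lemma}\label{lem-good}
A Haar-random tuple $x\in\fm^r$ is good with probability $\gg1$.
\end{lemma}
\begin{proof}
\emph{Conditions} (G1)--(G4). Choose a basis $(w_l)$ of $\ol I$ such that $(p^{j_l}w_l)$ is a basis of $\ol\fm$. Let $U$ be the $r\times n$ matrix of coordinates of the $x_i$ in the latter basis. Suppose that the leading $r\times r$ minor of $U$ is a unit. Row reduction then shows that the $x_i$ have the same span as vectors $p^{j_i}w_i'$, where $w_i'\in w_i+\sum_{l>r}\Z_pw_l$. So (G4) holds.

First choose $x_1,\dots,x_b$. The leading $b\times b$ minor of $U$ is a unit with probability greater than $0.28$. For each of the at most $N$ maximal ideals $P$ of $O$, the subgroup $\fm\cap PI$ of $\fm$ is proper. So (G1) fails with probability at most $Np^{-b}$.

It suffices to check (G2) on $Z[p]^b$. Fix a nonzero $(s_i)\in Z[p]^b$. By Lemma~\ref{lem-ext}(b), the element $\sum s_ix_i$ is uniformly distributed in an elementary abelian subgroup of $\fm/\fm^2$ of order at least $p^{\lambda-1}$. The kernel of $\fm/\fm^2\to\ol\fm/\ol{\fm^2}$ is cyclic, so it meets this subgroup in at most $p$ elements.By Lemma~\ref{lem-ext}(a), condition (G2) therefore fails with probability at most $p^{2bN/\lambda+2-\lambda}$. All three requirements on $x_1,\dots,x_b$ hold together with probability at least $\frac14$.

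Now choose $x_{b+1},\dots,x_r$ in turn. To secure (G3) and make the leading $i\times i$ minor a unit, the element $x_i$ need only avoid two subgroups of index $p$ in $\fm$. This has probability at least $\frac14$. Hence (G1)--(G4) hold with probability at least $4^{-r}$.

\smallskip
\emph{Condition} (G5). It is enough to show that (G5) fails with probability at most $p^{-N/2}$, because this is less than $\frac12\cdot4^{-r}$.

Each $\phi\in\Hom(\fm^2,\F_p)$ defines a symmetric bilinear form $(y,y')\mapsto\phi(yy')$ on $\fm/p\fm$. Put $\rho=\lceil4N^{1/6}\rceil$, and suppose that this form has rank at least $\rho$. The linear forms $\phi(x_i\,\cdot)$ with $i\le a$ are independent and uniform in a space of dimension at least $\rho$.

By projecting to $\F_p^\rho$, we see that they span a space of dimension less than $\rho/2$ with probability at most $p^{\rho^2-a\rho/2}$. If they span a larger space, then they all vanish on $x_{a+1},\dots,x_{2a}$ with probability at most $p^{-a\rho/2}$.

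There are $p^N$ choices of $\phi$, and $a\rho/2\ge2N$. So, outside an event of probability at most $p^{-N/2}$, every element of
$$L=\{\phi\in\Hom(\fm^2,\F_p):\phi(x_ix_j)=0\text{ for all }i,j\}$$
has rank less than $\rho$. Assuming this, we bound $\dim L$, which is the number of generators in (G5).

Put $f=\lceil\log_2(N+1)\rceil$, and choose $\phi_0\in L\otimes\F_{p^f}$ of maximal rank. We claim that $\psi(yy')=0$ whenever $\psi\in L$ and $y,y'$ lie in the radical of $\phi_0$. Otherwise, border a maximal nonzero minor of $\phi_0$ by $y$ and $y'$. The resulting minor of $\phi_0+t\psi$ is a polynomial in $t$ of degree at most $N$ with nonzero linear term. It is nonzero at some $t\in\F_{p^f}$, contradicting the choice of $\phi_0$.

Write $\phi_0$ as an $\F_{p^f}$-linear combination of $\phi_1,\dots,\phi_f\in L$, and set
$$\fa=\{y\in\fm:\phi_i(y\fm)=0\text{ for all }i\}.$$
This is an ideal of $R$, because $\fm$ is one. We have $\len(\fm/\fa)\le f\rho$, and by the claim every element of $L$ vanishes on $\fa^2$. The first inequality in~\eqref{eq-max} now gives
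\[\dim L\le\len(\fm^2/\fa^2)\le\lambda f\rho\le N^{9/10}.\qedhere\]
\end{proof}

\section{Bounds for the count of local orders}\label{sec-local}

In this section we prove Theorem~\ref{thm-local} by counting pairs $(R,x)$ in which $x$ is good for $R$.

\subsection{The profile of a pair}
Given such a pair, put
$$\fn=\{y\in O[1/p]:yx_i\in\fm^2\text{ for }1\le i\le b\}.$$
By (G1), we have $\fm^2\subset B_r\subset\fm\subset\fn\subset I$. Define the following invariants:
\begin{itemize}[leftmargin=2em]
\item $\kappa'=\len(I/\fn)$;
\item $(g_t)$ is the type of $\ol\fn/\ol{B_r}$, and $(c_t)$ is the type of its quotient $\ol\fn/\ol\fm$;
\item $p^\theta$ is the exponent of $\ol\fm/\ol{B_r}$.
\end{itemize}
Since $p^h\fm\subset\fm^2$, we have $\theta\le h$. The \emph{profile} of $(R,x)$ is the list $\big(k,I,\kappa,\kappa',d,h,\theta,(g_t),(c_t)\big)$.

\begin{lemma}\label{lem-len}
We have $\kappa\le\kappa'$ and $\len(I/\fm)\le2\kappa'+\sum_tc_t$. Moreover,
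\begin{equation}\label{eq-index}
k+\epsilon\ \ge\ \sum_t(g_t+c_t)+r\theta+\frac{\kappa'}2+(b-1)d+b(h-\theta).
\end{equation}
\end{lemma}
\begin{proof}
Put $\nu=\len(O/I)$. We first show that $\len(\fn/\fm^2)\le\nu$. For this we may make an unramified extension of scalars. By (G1), some linear combination $y$ of $x_1,\dots,x_b$ then generates $I$. We have $\fn\subset y^{-1}\fm^2$ and $\len(y^{-1}\fm^2/\fm^2)=\nu$, which proves the bound. Since $\len(I/\fm^2)=\nu+\kappa$, it follows that $\kappa'\ge\kappa$.

Next, $h(I)\le h(\fn)\le h$. By~\eqref{eq-bar} and Lemma~\ref{lem-ext}(c),
$$\len(I/\fm)=\kappa'+\sum_tc_t+h-h(\fn)\le2\kappa'+\sum_tc_t.$$

Finally, the index of $\Z_p+\fm$ in $O$ is $p^{k+d}$, so
$$k+d=\nu+\kappa'-h(\fn)+\sum_tc_t .$$
Conditions (G2) and (G3) give $\len(\ol{B_r}/\ol{\fm^2})\ge b(h+d)+(r-b)\theta$. Hence, by~\eqref{eq-bar},
$$\sum_tg_t\le\nu-h(\fm^2)+h(\fn)-b(h+d)-(r-b)\theta .$$
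Eliminating $\nu$ yields
$$\sum_t(g_t+c_t)+r\theta+\kappa'+(b-1)d+b(h-\theta)\le k+2h(\fn)-h(\fm^2).$$
By Lemma~\ref{lem-ext}(c), the right side is at most $k+\kappa'/2+\epsilon$.
\end{proof}

We had $\len(O/I)\ll k$. Together with~\eqref{eq-index}, this shows that there are $\ll(k+1)^{O_N(1)}$ profiles with a given $k$. To each profile we attach the exponent
$$E=\sum_tc_t(g_t-c_t+r)+2N^{9/10}\kappa'+2Nd .$$

\begin{prop}\label{prop-count}
For any set $\mathcal R$ of orders in $O$, we have
$$\sum_{R\in\mathcal R}[O:R]^{-\alpha}\ll\sum p^{E-\alpha k},$$
where the sum on the right is over the distinct profiles of pairs $(R,x)$ with $R\in\mathcal R$.
\end{prop}
\begin{proof}
Fix a profile and a tuple $x\in I^r$. We count the orders $R$ for which $x$ is good with this profile, in four steps.
\begin{enumerate}[leftmargin=2em]
\item By (G5) and (C3), there are $\ll p^{N^{9/10}\kappa}$ choices for $\fm^2\subset I^2$. This choice determines $\fn$.
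\item The lattice $R+\fn$ contains $\Z_p+\fn$ with index at most $p^d$. By (C2), there are at most $p^{Nd}$ choices for it. This choice determines $B_r$, because $\fn x_i\subset\fm^2$ for $i\le b$.
\item By (C1), there are $\ll p^{\sum c_t(g_t-c_t)}$ choices for $\ol\fm$ between $\ol{B_r}$ and $\ol\fn$. This choice determines $\Z_p+\fm$.
\item By (C2), there are at most $p^{Nd}$ choices for $R$.
\end{enumerate}

Now give $I^r$ its Haar probability measure. By Lemma~\ref{lem-good}, for each $R$ the good tuples have measure $\gg[I:\fm]^{-r}$. So, up to a constant, $\sum_{R\in\mathcal R}p^{-\alpha k}$ is bounded by the sum over profiles of the integral over $x$ of $\sum_Rp^{-\alpha k}[I:\fm]^r$, where $R$ runs over the orders just counted. By Lemma~\ref{lem-len}, we have $[I:\fm]^r\le p^{2r\kappa'+r\sum c_t}$. The proposition follows, since $2r\le N^{9/10}$ and $\kappa\le\kappa'$.
\end{proof}

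\subsection{Estimating the exponent}
Call an index $t$ critical if the pair $(g_t,c_t)$ is critical. Both sequences are monotone, so the critical indices form an interval. Let $\tau$ be their number.

\begin{lemma}\label{lem-crit}
We have $\tau\le\theta$. At most $2\kappa'/N$ critical indices satisfy $g_t+r>n$.
\end{lemma}
\begin{proof}
Put $G=\ol\fn/\ol{B_r}$. Since $p^\theta$ kills $\ol\fm/\ol{B_r}$, the module $\ol\fn/\ol\fm$ surjects onto $p^\theta G$. Hence $c_t\ge g_{t+\theta}$. So $t$ and $t+\theta$ cannot both be critical, which gives $\tau\le\theta$.

If $t>j_r$, then (G4) shows that $p^{t-1}G$ is a subquotient of $\Z_p^{n-r}$, and so $g_t+r\le n$. It remains to count the critical indices that are at most $j_r$. Suppose that there is one, and let $t$ be the least.

The module $p^{t-1}(\ol I/\ol\fm)$ surjects onto $(\Z/p^{j_r-t+1}\Z)^{n-r}$. Its submodule $p^{t-1}(\ol\fn/\ol\fm)$ is generated by $c_t<0.45n$ elements. The quotient by this submodule is a quotient of $I/\fn$. Therefore
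\[\kappa'\ge(n-r-0.45n)(j_r-t+1)\ge\tfrac N2(j_r-t+1).\qedhere\]
\end{proof}

Define the integer
$$D=k+\epsilon-\sum_{t\text{ critical}}(g_t+r+c_t).$$
Clearly $k\le D+2N\tau$. By~\eqref{eq-index} and the inequalities $\tau\le\theta\le h$ and $b\le r$, we have
\begin{equation}\label{eq-D}
D\ \ge\sum_{t\text{ not critical}}(g_t+c_t)+\frac{\kappa'}2+(b-1)d+b(h-\tau)\ \ge\ 0 .
\end{equation}

\begin{prop}\label{prop-exp}
Every profile satisfies $E-\alpha k\le\alpha\epsilon-\tau-2D$.
\end{prop}
\begin{proof}
For critical $t$, write
$$c_t(g_t-c_t+r)=\alpha(g_t+r+c_t)-F(g_t+r,c_t).$$
By Lemma~\ref{lem-F}(a), we have $F(g_t+r,c_t)\ge1$ if $g_t+r\le n$. In every case, $F(g_t+r,c_t)\ge F(g_t,c_t)-rN\ge1-rN$. By Lemma~\ref{lem-crit}, the critical indices therefore contribute at most $\alpha(k+\epsilon-D)-\tau+2r\kappa'$ to $E$.

For the other indices, Lemma~\ref{lem-F}(b) and the bound $r\le\eta N$ give $c_t(g_t-c_t+r)\le(\alpha-\eta N)(g_t+c_t)$. Thus
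$$E\le\alpha(k+\epsilon-D)-\tau+(\alpha-\eta N)\sum_{t\text{ not critical}}(g_t+c_t)+3N^{9/10}\kappa'+2Nd.$$
For large $N$, we have $3N^{9/10}\le\frac12(\alpha-\eta N)$ and $2N\le(b-1)(\alpha-\eta N)$. By~\eqref{eq-D}, the last three terms then add up to at most $(\alpha-\eta N)D$. The proposition follows, since $\eta N\ge2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-local}}
There are $\ll(1+\tau+D)^{O_N(1)}$ profiles with given $\tau$ and $D$. Propositions~\ref{prop-count} and~\ref{prop-exp} give
$$\sum_R[O:R]^{-\alpha}\ll p^{\alpha\epsilon}\sum_{\tau,D\ge0}(1+\tau+D)^{O_N(1)}p^{-\tau-2D}\ll p^{\alpha\epsilon}.$$
Since $\alpha\epsilon\le8Nv/\lambda=8N^{1/3}v$, this proves the first assertion.

Now let $v=0$. The orders all of whose profiles have $\tau\ge2$ or $D\ge1$ contribute $\ll p^{-2}$. Any other order has a profile with $D=0$ and $\tau\le1$. By~\eqref{eq-D}, it then has $\kappa=d=0$ and $h\le1$. In other words,
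$$R=\Z_p+\fm,\qquad I^2\subset\fm\subset I,\qquad p\in I.$$
Since $O$ is unramified, we can write $O=O'\times O''$ with $I=pO'\times O''$. There are at most $2^N$ such decompositions. If $R\ne O$, then $O'$ has rank $g+1\ge2$, and $R=R'\times O''$ with
$$\Z_p+p^2O'\subset R'\subset\Z_p+pO'.$$

Such an $R'$ corresponds to a subspace of $\F_p^g$. If the subspace has codimension $l$, then $R$ has index $p^{g+l}$. So the orders with given $(g,l)$ contribute $\ll p^{-F(g,l)}$. By Lemma~\ref{lem-F}(a), this is $\ll p^{-1-\delta}$ for some $\delta=\delta(N)\in(0,1]$, unless $(g,l)=(n,c)$. In that last case the number of nonstandard orders is $\binom nc_p-p^{c(n-c)}\ll p^{\gamma-2}$, and they contribute $\ll p^{-2}$. \qed

\section{Asymptotic formulae for torsion in class groups}

In this section we deduce Theorems~\ref{thm-main}--\ref{thm-gauss}. Fix $H=\prod_i\Z/m_i\Z$ with at most $N/6$ factors, and a positive integer $m$ with $mH=0$. Implied constants may now depend on $N$, $H$ and $m$. Counting isomorphism classes of orders with weight $1/\#\Aut(\cO)$ is the same as counting the orders inside each $K\in\Sigma$ with weight $1/\#\Aut(K)$.

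\subsection{Cores}
Call an order in $K$ a \emph{core} if it is not standard at any prime $p\nmid m\disc K$. Given any order $\cO\subset K$, let $q$ be the product of the primes $p\nmid m\disc K$ at which it is standard. Replacing $\cO_p$ by $\cO_{K,p}$ at these primes produces a core $\cO_0$.

Conversely, take a core $\cO_0$ and a squarefree $q$ prime to $m\disc\cO_0$. Exactly $q^{\gamma-1}$ orders give rise to the pair $(\cO_0,q)$, and each has discriminant $q^{2e}\disc\cO_0$.

\begin{prop}\label{prop-cores}
The following sum over all fields $K$ of degree $N$ and all cores $\cO_0\subset K$ converges:
$$\sum_K|\disc K|\sum_{\cO_0}\frac{\#\Hom(\Cl(\cO_0),H)}{|\disc\cO_0|^{\alpha/2}}.$$
\end{prop}
\begin{proof}
The kernel of $\Cl(\cO_0)\to\Cl(\cO_K)$ is a quotient of $\bigoplus_p\cO_{K,p}^\times/\cO_{0,p}^\times$. Each summand is generated by at most $2N$ elements. Landau's bound $\#\Cl(\cO_K)\ll_\varepsilon|\disc K|^{1/2+\varepsilon}$ therefore gives
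\begin{equation}\label{eq-trivial}
\#\Hom(\Cl(\cO_0),H)\ll|\disc K|^{N/12+1}\prod_{p\mid[\cO_K:\cO_0]}(\#H)^{2N}.
\end{equation}

After inserting this bound, the sum over cores is an Euler product. By Theorem~\ref{thm-local}, its factor at $p\nmid m\disc K$ is $1+O(p^{-1-\delta})$. Its factor at any other $p$ is $\ll p^{8N^{1/3}v_p(\disc K)}$. The product is thus $\ll|\disc K|^{8N^{1/3}+1}$, and the term belonging to $K$ is
$$\ll|\disc K|^{-\alpha/2+N/12+8N^{1/3}+3}\le|\disc K|^{-N/500}.$$
Here we used that $\frac12(3-2\sqrt2)-\frac1{12}>0.0024$. The sum over $K$ converges by~\eqref{eq-LOT}.
\end{proof}

Let $\cO$ correspond to $(\cO_0,q)$. Put $S_H(\cO_0)=\prod_iS_{m_i}(\cO_0)$. For $\xi=(\xi_i)\in S_H(\cO_0)$, define the finite \'etale $\Q$-scheme
$$Y_\xi=\prod_i\{t\in T_K:t^{m_i}=\xi_i\}.$$
It is a torsor under $Y_1=T_K[H]$. Let $\beta_\xi+1$ be its number of closed points, so that $\beta_1=\beta(K,H)$. Put
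$$f_\xi(q)=\prod_{p\mid q}\#Y_\xi(\Q_p).$$
Then $f_\xi\le f_1$. By the Chebotarev density theorem, $f_\xi(p)$ has mean value $\beta_\xi+1$ over the primes. In particular, $\beta_\xi\le\beta_1$.

\begin{lemma}\label{lem-mult}
We have
$$\#\Hom(\Cl(\cO),H)=\frac{\#\Hom(\Cl(\cO_0),H)}{\#S_H(\cO_0)}\sum_{\xi\in S_H(\cO_0)}f_\xi(q).$$
\end{lemma}
\begin{proof}
Let $p\mid q$. The group $\cO_{K,p}^\times/\cO_p^\times$ is an extension of $(\cO_K/p)^\times/\F_p^\times=T_K(\F_p)$ by a $p$-group. Since $p\nmid m$, its $m_i$-torsion has the same size as $T_K[m_i](\Q_p)$.

For the same reason, $\cO_p^\times K_p^{\times m_i}=\Z_p^\times K_p^{\times m_i}$. The valuations of $\xi_i$ are multiples of $m_i$, and $p$ is unramified. So $\xi_i$ lies in this group exactly when it is an $m_i$-th power in $T_K(\Q_p)=K_p^\times/\Q_p^\times$. It follows that
$$\prod_i\#\cI(\cO)[m_i]=f_1(q)\prod_i\#\cI(\cO_0)[m_i],$$
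and that $f_\xi(q)$ equals $f_1(q)$ if $\xi\in S_H(\cO)$ and vanishes otherwise. Now apply Proposition~\ref{prop-formula} to both $\cO$ and $\cO_0$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm-main} and~\ref{thm-moments}}
Fix a core $\cO_0$, and let $\sum^*$ denote a sum over squarefree $q$ prime to $m\disc\cO_0$. Let $L$ run over the $\beta_\xi+1$ residue fields of $Y_\xi$. The series $\sum^*f_\xi(q)q^{-s}$ is $\prod_L\zeta_L(s)$ times an Euler product that converges absolutely for $\Re s>\frac12$. The Ikehara--Delange Tauberian theorem and partial summation give
\begin{equation}\label{eq-tauber}
\sideset{}{^*}\sum_{q\le Q}q^{\gamma-1}f_\xi(q)\sim\frac{C_\xi(\cO_0)}{\gamma}\,Q^\gamma(\log Q)^{\beta_\xi},
\end{equation}
where
$$C_\xi(\cO_0)=\frac1{\beta_\xi!}\prod_p\Big(1-\frac1p\Big)^{\beta_\xi+1}\Big(1+\mathbf 1_{p\nmid m\disc\cO_0}\frac{f_\xi(p)}p\Big)>0.$$

We also need a bound that is uniform in $K$. Since $f_1(p)\le(\#H)^N$, the standard upper bound for nonnegative multiplicative functions~\cite[Theorem~III.3.5]{Te} gives, for $Q\ge1$,
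$$\sideset{}{^*}\sum_{q\le Q}f_1(q)\ll\frac Q{\log3Q}\sideset{}{^*}\sum_{q\le Q}\frac{f_1(q)}q\ll\frac Q{\log3Q}\prod_L\zeta_L\Big(1+\frac1{\log3Q}\Big),$$
where $L$ now runs over the residue fields of $Y_1$.

These fields have bounded degree and are unramified outside $m\disc K$. So $|\disc L|\ll|\disc K|^{O_{N,H}(1)}$. The convexity bound gives $(s-1)\zeta_L(s)\ll_\varepsilon|\disc L|^\varepsilon$ for $1<s\le2$. Hence
\begin{equation}\label{eq-unif}
\sideset{}{^*}\sum_{q\le Q}q^{\gamma-1}f_\xi(q)\ll|\disc K|\cdot Q^\gamma(\log3Q)^{\beta(K,H)}.
\end{equation}

The orders with core $\cO_0$ and $|\disc\cO|\le X$ are those with $q\le Q=(X/|\disc\cO_0|)^{1/(2e)}$. Note that $Q^\gamma=(X/|\disc\cO_0|)^{\alpha/2}$. Put $\beta=\beta(\Sigma,H)$, sum Lemma~\ref{lem-mult} over these orders, and divide by $X^{\alpha/2}(\log X)^\beta$.

By~\eqref{eq-unif}, the result is bounded by a constant times the term of Proposition~\ref{prop-cores} belonging to $\cO_0$. So we may sum~\eqref{eq-tauber} over all cores by dominated convergence. We obtain
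\begin{equation}\label{eq-asymp}
\sum_{|\disc\cO|\le X}\frac{\#\Hom(\Cl(\cO),H)}{\#\Aut(\cO)}\sim A(\Sigma,H)\,X^{\alpha/2}(\log X)^\beta,
\end{equation}
where the sum is over isomorphism classes of orders in the fields of $\Sigma$, and
$$A(\Sigma,H)=\frac1{\gamma(2e)^\beta}\sum_{K\in\Sigma}\ \sum_{\cO_0\subset K}\frac{\#\Hom(\Cl(\cO_0),H)}{\#\Aut(K)\,\#S_H(\cO_0)\,|\disc\cO_0|^{\alpha/2}}\sum_{\substack{\xi\in S_H(\cO_0)\\\beta_\xi=\beta}}C_\xi(\cO_0).$$

This constant is positive, since the term with $\xi=1$ and $\cO_0=\cO_K$ is present for any $K$ that attains the maximum $\beta$. Dividing~\eqref{eq-asymp} by the same formula for the trivial group proves Theorem~\ref{thm-moments}, with $C=A(\Sigma,H)/A(\Sigma,0)$. Theorem~\ref{thm-main} is the case $H=\Z/m\Z$. \qed

\begin{remark}
The bound on the number of generators of $H$ was used only in~\eqref{eq-trivial}. Removing it is equivalent to the conjecture that $\#\Cl(\cO_K)[m]\ll_{m,\varepsilon}|\disc K|^\varepsilon$ for all $m$ and all fields of degree $N$. Indeed, that conjecture gives~\eqref{eq-trivial} for every $H$. Conversely, \eqref{eq-asymp} for $H=(\Z/m\Z)^j$ and $X=|\disc K|$ gives $\#\Cl(\cO_K)[m]^j\ll_j|\disc K|^{\alpha/2+1}$.
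\end{remark}

The case of the trivial group has a consequence that we use twice below. Each core accounts for a positive limiting proportion of the orders, and these proportions sum to $1$. Hence, to show that a property holds with a given limiting proportion, it suffices to show this among the orders with each fixed core.

\subsection{Proof of Theorem~\ref{thm-two}}
Here $T_K[2]=\F_2^N/\F_2$ is the set of subsets of $\{1,\dots,N\}$ up to complement.

If $N$ is prime, then every transitive group contains an $N$-cycle, which acts freely on the nontrivial elements of $T_K[2]$. So there are at most $(2^{N-1}-1)/N$ orbits of such elements, with equality for cyclic fields. This proves (b).

For (a), the group $S_N$ has $(N-1)/2$ orbits of nontrivial elements. The classes $\pm1$ are distinct, lie in $S_2(\cO)$ for every order $\cO$, and satisfy $Y_{\pm1}=T_K[2]$. By Proposition~\ref{prop-formula}, they contribute exactly $2^{-u}\#\cI(\cO)[2]$ to $\#\Cl(\cO)[2]$.

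We claim that for every other $\xi\in S_2(\cO_0)$, the set $Y_\xi(\Q_p)$ is empty for a positive density of primes. Suppose not. The norm of $\xi$ is a square up to sign, and $N$ is odd. After changing the sign of $\xi$, we may therefore assume that its norm is a square. If $\xi\in\Q_p^\times K_p^{\times2}$, then taking norms shows that $\xi\in K_p^{\times2}$. So $\xi$ is a square at a set of primes of density one. It is then a square in $K$, a contradiction.

It follows that $\beta_\xi<\beta_1$ for $\xi\ne\pm1$, so these classes do not contribute to $A(\Sigma,\Z/2\Z)$. This gives the two asymptotics in (a). It also follows that $f_\xi(q)=0$ for almost all $q$, since almost all integers have a prime factor in any given set of primes of positive density. This gives the last assertion of (a). \qed

\subsection{Proof of Theorem~\ref{thm-gauss}}
Take $H=\Z/m\Z$ and fix a core $\cO_0\subset K$. By Lemma~\ref{lem-mult},
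$$\log\#\Cl(\cO)[m]=\sum_{p\mid q}g(p)+O_{\cO_0}(1),\qquad\text{where }g(p)=\log\#T_K[m](\Q_p).$$
The values $g(p)$ are bounded. By the Chebotarev density theorem,
$$\sum_{p\le Q}\frac{g(p)}p=\mu_{K,m}\log\log Q+O_K(1),\qquad\sum_{p\le Q}\frac{g(p)^2}p=\sigma_{K,m}^2\log\log Q+O_K(1).$$
We have $\sigma_{K,m}>0$, because $g(p)=(N-1)\log m$ for a positive density of primes.

Let $q$ be uniform among the squarefree integers up to $Q$ that are prime to $m\disc\cO_0$. The Erd\H os--Kac theorem for additive functions that are bounded on primes (see~\cite{GS}) says that $\sum_{p\mid q}g(p)$ is asymptotically normal, with mean and variance given by the two displayed sums. By partial summation, the same holds when $q$ has weight $q^{\gamma-1}$. Since $\log\log Q=\log\log X+O_{\cO_0}(1)$, the first assertion follows.

For the second, let $\ell^j>1$ be a prime power. Then $\mu_{K,\ell^j}>\mu_{K,\ell^{j-1}}$, where $\mu_{K,1}=0$. By the first assertion, $\#\Cl(\cO)[\ell^j]/\#\Cl(\cO)[\ell^{j-1}]$ tends to infinity in probability among the orders with a given core. So, for each $i$, the group $(\Z/\ell^j\Z)^i$ embeds in $\Cl(\cO)$ for $100\%$ of orders. Applying this to the finitely many primes dividing the order of the given group completes the proof. \qed

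\end{document}
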